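\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Os}{O^{*}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Eval}{\operatorname{Eval}}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}

\title{Streaming Pattern Matching in the Space of One Comparison:\\
High Moments and Symmetric Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
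\maketitle

\begin{abstract}
For every fixed $p>2$, we approximate the $L_p$ distance between a
preprocessed length-$m$ pattern and every window of a streaming text,
to relative error $\eps$, using
\[
 m^{1-2/p}\,(\eps^{-1}\log m)^{O(1)}\quad\text{bits}
\]
and $(\eps^{-1}\log m)^{O(1)}$ amortized time per symbol. The exponent
of $m$ is optimal, even for a single window. Up to the same factor, we
obtain optimal space for every symmetric norm of bounded cotype. For an
arbitrary symmetric norm, matching takes polylogarithmic space exactly
when estimating one distance does.

These bounds follow from a black-box reduction of matching to the
comparison of two aligned strings. It applies to symbol costs that
satisfy a relaxed triangle inequality and a local factorization
condition. For Hamming distance it gives $(\eps^{-1}\log m)^{O(1)}$
space, in place of the recent $\eps^{-8/5}m^{2/5+o(1)}$ bound. Some
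condition on the cost is necessary: we exhibit a metric for which one
comparison takes polylogarithmic space and matching does not.
\end{abstract}

\section{Introduction and results}
\label{sec:introduction}

Let $P$ be a pattern of length $m$ and $T$ a text of length $n$, both
over $\Sigma=\{0,\ldots,U-1\}$. A norm $\ell$ on $\R^m$ defines the
text-to-pattern distances
\[
 \ell\bigl(P-T[s:s+m]\bigr),\qquad 0\le s\le n-m,
\]
where $T[a:b]=T[a]\cdots T[b-1]$. A streaming \emph{matcher} reports a
relative-$\eps$ estimate for alignment $s$ as soon as it has read
$T[s+m-1]$. When $n=m$ there is only one distance to estimate, and the
space needed for that is well understood. We ask how much more space
is needed for all alignments.

\paragraph{Model.}
We use the model of Uzna\'nski~\cite{Uzn26}. Preprocessing of $P$ may
take polynomial time and workspace. Afterwards, everything the
algorithm keeps is charged, including random seeds and all information
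about $P$. The text is read once and does not depend on the random
choices. We take $m\ge2$ and $\eps\le1/2$, with $n$, $U$ and $1/\eps$
polynomial in $m$. All estimates must hold together \emph{with high
probability}, that is, except with probability $n^{-c}$ for any chosen
constant $c$. Space is measured in bits and time is amortized over the
text. We write $\Os(f)$ for $f\cdot(\eps^{-1}\log m)^{O(1)}$, where the
exponent may depend on parameters declared fixed.

\begin{theorem}\label{thm:lp}
For every fixed $p\ge1$, relative-$\eps$ $L_p$ matching takes
$\Os(\max\{1,m^{1-2/p}\})$ space and $\Os(1)$ time per symbol.
Hamming matching takes $\Os(1)$ space and time per symbol.
For $p>2$ and $U>5\sqrt m$, space $\Omega(m^{1-2/p})$ is necessary.
\end{theorem}

A norm is \emph{symmetric} if it is invariant under permutations and
sign changes of the coordinates. Let $1^k$ be the vector of $k$ ones
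followed by zeros. Put $\nu(k)=\ell(1^k)$, normalize $\nu(1)=1$, and
define
\[
 \kappa_q=\max_{1\le a\le b\le m}\ \frac ba
      \left(\frac{\nu(a)}{\nu(b)}\right)^{q}\in[1,m],
 \qquad \kappa=\kappa_2 .
\]
Up to logarithmic factors, $\kappa$ is the squared maximum modulus of
concentration. B\l{}asiok, Braverman, Chestnut, Krauthgamer, and
Yang~\cite{BBC17} showed that this quantity determines the space needed
to estimate $\ell$ on one streamed vector.\footnote{The equivalence
follows from their Lemma~3.12 and a dyadic splitting of the sorted
coordinates. Our proofs do not use it.} As in their work, we assume an
oracle for $\ell$. We call it once per alignment, on a sorted vector
with $\Os(1)$ distinct values.

\begin{theorem}\label{thm:symmetric}
Fix $q\ge2$. Every symmetric norm has a relative-$\eps$ matcher with
space
\[
 \kappa\cdot(\kappa_q\,\eps^{-1}\log m)^{O(1)}
\]
and time $(\kappa_q\,\eps^{-1}\log m)^{O(1)}$ per symbol.
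If $U>5\sqrt m$, every matcher needs $\Omega(\kappa)$ space, even for
$n=m$ and $\eps=1/2$.
\end{theorem}

With $q=2$, the theorem shows that matching at constant accuracy takes
polylogarithmic space if and only if $\kappa$ is polylogarithmic.
If $\ell$ has cotype $q$ with constant $C$, then the cotype inequality
for $\floor{b/a}$ disjoint copies of $1^a$ gives $\kappa_q\le2C^q$.
For bounded $q$ and $C$, the space is therefore the optimal
$\Os(\kappa)$. At polynomial approximation factors, we get a tight
bound with no assumption on the norm.

\begin{corollary}\label{cor:coarse}
Fix $\eta>0$. For every symmetric norm and every $D\ge m^\eta$, matching
within a factor $D$ takes $(1+\kappa/D^2)\log^{O(1)}m$ space.
If $U>5\sqrt m$, it requires $\Omega(\kappa/D^2)$ space.
\end{corollary}

Our main tool is a reduction for additive distances. A \emph{cost} is a
symmetric function $\rho:\Sigma^2\to\R_{\ge0}$ that vanishes on the
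diagonal and has its nonzero values in $[m^{-O(1)},m^{O(1)}]$. It extends
to strings by $\rho(X,Y)=\sum_j\rho(X[j],Y[j])$. We call $\rho$
\emph{tame} if two conditions hold. First, for a constant $\lambda\ge0$
and all symbols $a_0,\ldots,a_k$,
\begin{equation}
 \rho(a_0,a_k)\le k^\lambda\sum_{i=1}^k\rho(a_{i-1},a_i).
                                                   \label{eq:triangle}
\end{equation}
Second, for every $0<\delta\le\eps$ and every center $c\in\Sigma$, there
are maps $\varphi_c,\chi_c$ from $\Sigma$ to a Euclidean space of
dimension $(m/\delta)^{O(1)}$ such that, for all $a,b\in\Sigma$,
\begin{equation}
\begin{gathered}
 \bigl|\rho(a,b)-\rho(a,c)-\rho(b,c)
       -\langle\varphi_c(a),\chi_c(b)\rangle\bigr|
   \le\delta\bigl(\rho(a,c)+\rho(b,c)\bigr),\\
 \|\varphi_c(a)\|^2\le M\rho(a,c),\qquad
 \|\chi_c(b)\|^2\le M\rho(b,c),
\end{gathered}                                      \label{eq:factor}
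\end{equation}
where $M=(\delta^{-1}\log m)^{O(1)}$. We require $\rho$ and $\varphi_c$
to be computable in polynomial time, and any one coordinate of
$\chi_c(b)$ in $(\delta^{-1}\log m)^{O(1)}$ time.

A \emph{comparator} preprocesses a string $X$ of length $L\le m$, reads
a string $Y$ of the same length once, and returns a relative-$\delta$
estimate of $\rho(X,Y)$ with high probability. It is \emph{fast} if its
total time after preprocessing is $L(\delta^{-1}\log m)^{O(1)}$.

\begin{theorem}\label{thm:transfer}
Suppose a tame cost has a comparator with space
$S\cdot(\delta^{-1}\log m)^{O(1)}$ for all $\delta\le\eps$, where
$S\ge1$. Then it has a relative-$\eps$ matcher with space $\Os(S)$.
If the comparator is fast, the matcher takes $\Os(1)$ time per symbol.
\end{theorem}

Condition~\eqref{eq:factor} cannot be dropped.

\begin{theorem}\label{thm:separation}
For infinitely many $m$, there is a metric with values in $\{0,1,2\}$ on
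an alphabet of size $m^{O(1)}$ that has a comparator with space
$(\delta^{-1}\log m)^{O(1)}$, while every relative-$1/4$ matcher needs
space $\exp\bigl(\Omega((\log\log m)^2/\log\log\log m)\bigr)$.
\end{theorem}

\paragraph{Prior bounds.}
Clifford and Starikovskaya~\cite{CS16} gave a Hamming matcher with
$\Os(\sqrt m)$ space. Chan, Golan, Kociumaka, Kopelowitz, and
Porat~\cite{CGK20} improved its dependence on $\eps$. Starikovskaya,
Svagerka, and Uzna\'nski~\cite{SSU20} obtained $\Os(\sqrt m)$ space for
$L_p$ with $p\le2$, even when the pattern is streamed.
Uzna\'nski~\cite{Uzn26} lowered the exponent for Hamming and $L_1$
matching, to space $\eps^{-8/5}m^{2/5+o(1)}$. We are not aware of a
published sublinear-space matcher for $p>2$ or for general symmetric
norms. For one $L_p$ distance, the exponent $1-2/p$ is due to
Bar-Yossef, Jayram, Kumar, and Sivakumar~\cite{BJKS04} and Indyk and
Woodruff~\cite{IW05}. Braverman, Wei, and Zhou~\cite{BWZ21} estimate
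symmetric norms of the frequency vector of a sliding window. That
problem has no pattern to realign at each step.

Our powers of $\eps^{-1}$ and $\log m$ are large and not optimized. For
Hamming distance with $\eps=m^{-a}$, we improve on~\cite{Uzn26} only for
small $a$. The time bounds there are worst-case, whereas ours are
amortized. We also leave a gap at relative error $\eps$ when every
$\kappa_q$ is large. For the sum of the $k$ largest magnitudes, our
bounds are $\Omega(m/k)$ and $\Os((m/k)^{O(1)})$.

\medskip
The reduction runs the comparator at a few alignments, called anchors.
If the pattern is close to the text at an anchor and at another
alignment, their offset is an approximate period of the pattern. We
apply~\eqref{eq:factor} at each text position, centered at a pattern
symbol a random approximate period away. The term $\rho(b,c)$, which
may be expensive to estimate, is then the same for both alignments and
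cancels. What remains is a quantity depending only on the pattern and a
correlation of two vectors of small Euclidean norm. Both can be
estimated in $\Os(1)$ space. An anchor may stop being useful where an
approximate period of the pattern breaks. We show that $O(\log^2m)$
prefix lengths account for all such breaks, and we place anchors more
densely near them.

Several ingredients are borrowed. We estimate the correlation by the
Fourier-energy sampling of~\cite[Lemma~2.1]{Uzn26}; see also Crouch and
McGregor~\cite{CM11}. Filtering alignments through growing prefixes is
due to Porat and Porat~\cite{PP09}, and approximate periods are central
to streaming $k$-mismatch algorithms~\cite{CKP19}. Ball growing, Bohr
sets and distinct subset sums are standard in additive
combinatorics~\cite{TV06}. We pass from additive costs to norms through
level sets, as in~\cite{IW05,BBC17}.

Section~\ref{sec:summary} turns a comparator into a summary that serves
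many shifts. Section~\ref{sec:matcher} proves
Theorem~\ref{thm:transfer}. Section~\ref{sec:norms} proves
Theorems~\ref{thm:lp} and~\ref{thm:symmetric}. The appendices treat
numerical precision, Corollary~\ref{cor:coarse}, and
Theorem~\ref{thm:separation}.

\section{The shift summary}
\label{sec:summary}

In this section and the next, $\rho$ and $S$ are as in
Theorem~\ref{thm:transfer}. We put $\tau=2^\lambda$, the constant
in~\eqref{eq:triangle} for two steps. For $x:\Z_N\to\R$, let
$\widehat x(\theta)=N^{-1/2}\sum_vx(v)\omega^{-\theta v}$, where
$\omega=e^{2\pi\mathrm i/N}$. The $k$-fold sumset of $A$ is written $kA$.

The approximate periods of a string may form a complicated set. We
first replace it by sets with short descriptions.

\begin{lemma}\label{lem:sets}
Let $N\le3m$ and $0\in A=-A\subseteq\Z_N$. In polynomial time and with
high probability, one can find symmetric sets $A',B,B'\subseteq\Z_N$ with
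\[
 A\subseteq A',\qquad 0\in B,\qquad A'+B\subseteq B'\subseteq kA,
 \qquad |B'|\le2|B|,
\]
where $k=O(\log^3m)$. Membership in $A'$ and in $B$ can be tested in
polylogarithmic time from a description of polylogarithmic size.
\end{lemma}
\begin{proof}
Put $L=\ceil{\log_2N}+1$ and $\eta=1/(30L)$. All sumsets have size at
most $N$, so for some $j=O(L/\eta^2)$ the set $Z=jA$ satisfies
$|Z+A|\le(1+\eta^2)|Z|$. Draw $\theta$ with probability
$|\widehat{\mathbf 1_Z}(\theta)|^2/|Z|$. By the Parseval identity,
\[
 f(u):=\E\bigl[1-\cos(2\pi\theta u/N)\bigr]=1-\frac{|Z\cap(Z+u)|}{|Z|}.
\]
Thus $f\le\eta^2$ on $A$, and $f=1$ outside $2jA$. Let
$\beta(u)=\E\dist(\theta u/N,\Z)$. For $0\le x\le1/2$ we have
$x^2\le1-\cos2\pi x\le2\pi x$, so $f/(2\pi)\le\beta\le\sqrt f$. Hence
$\beta\le\eta$ on $A$, and $\beta>1/7$ outside $2jA$.

Store $O(\eta^{-2}\log n)$ independent draws of $\theta$, and let
$\widetilde\beta$ be the corresponding empirical mean. It is symmetric,
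subadditive, and exactly computable. By Hoeffding's inequality, it is
within $\eta$ of $\beta$ everywhere with high probability. The sets
$B_i=\{u:\widetilde\beta(u)\le2\eta i\}$ then satisfy $A\subseteq B_1$
and $B_1+B_i\subseteq B_{i+1}$. Also $B_L\subseteq2jA$, because
$\beta\le3\eta L<1/7$ on $B_L$. Since $2^L>N$, some $0\le i<L$ has
$|B_{i+1}|\le2|B_i|$. Take $A'=B_1$, $B=B_i$, and $B'=B_{i+1}$.
\end{proof}

The next lemma is a vector-valued form of the estimator
in~\cite{Uzn26}.

\begin{lemma}\label{lem:fourier}
Let $x=(x_\xi)\ne0$ and $w=(w_\xi)$ be finite families of real functions
on $\Z_N$. Draw $(\xi,\theta)$ with probability
$\pi_{\xi,\theta}\ge|\widehat x_\xi(\theta)|^2/(4\|x\|^2)$, and put
\[
 Y(u)=\pi_{\xi,\theta}^{-1}\operatorname{Re}\bigl(\omega^{-\theta u}\,
   \widehat x_\xi(\theta)\,\overline{\widehat w_\xi(\theta)}\bigr).
\]
Then $\E Y(u)=\sum_{\xi,v}x_\xi(v-u)w_\xi(v)$ and
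$\E Y(u)^2\le4\|x\|^2\|w\|^2$ for every $u$.
\end{lemma}
\begin{proof}
The function $v\mapsto x_\xi(v-u)$ has transform
$\omega^{-\theta u}\widehat x_\xi(\theta)$, so the Parseval identity
gives the mean. The second moment is at most
$4\|x\|^2\sum_{\xi,\theta}|\widehat w_\xi(\theta)|^2=4\|x\|^2\|w\|^2$.
\end{proof}

A \emph{summary} is a data structure that is built in one pass over an
input $y$, after preprocessing. It uses $\Os(S)$ bits throughout,
including the preprocessed data. Once $y$ has been read, it answers each
query in $\Os(1)$ time, with a number or with $\bot$. If the comparator
is fast, building it takes $\Os(1+|y|)$ time. For each fixed $y$, its
guarantees hold for all queries with high probability.

\begin{proposition}\label{prop:cyclic}
Fix $N\le3m$, a cyclic string $X\in\Sigma^{\Z_N}$, and $D,\delta>0$ with
$1/\delta=\Os(1)$. Fix $I\subseteq\Z_N$ whose membership test takes
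$\Os(1)$ space and time. For $y=(y_j)_{j\in I}$, put
\[
 \Delta(u)=\sum_{j\in\Z_N}\rho(X[j],X[j+u]),\qquad
 \Phi(u)=\sum_{j\in I}\rho(X[j-u],y_j).
\]
There is a summary of $y$ that answers a query $u\in\Z_N$ with $\bot$ or
with a number within $\delta D$ of $\Phi(u)$. It returns a number
whenever $\Delta(u)\le D$ and $\Phi(0)\le D$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:sets} to $A=\{u:\Delta(u)\le D\}$.
By~\eqref{eq:triangle},
\[
 \Delta(v)\le D_1:=k^{\lambda+1}D=\Os(D)\qquad(v\in B').
\]
Let $\delta'\le\eps$ be a sufficiently small constant multiple of
$\min\{\eps,\delta D/D_1\}$. Run the comparator at accuracy $\delta'$ to
estimate $\Phi(0)$. Answer $\bot$ if this estimate exceeds $2D$ or if
$u\notin A'$. Neither happens when $\Delta(u),\Phi(0)\le D$. In the
remaining case, $u\in A'$ and $\Phi(0)\le4D$.

\paragraph{Cancellation.}
Apply~\eqref{eq:factor} at accuracy $\delta'$ with $a=X[j-u]$, $b=y_j$,
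and $c=X[j-v]$. Sum over $j\in I$ and average over uniform $v\in B$.
This gives
\[
 |\Phi(u)-G(u)-V-R(u)|\le\delta'(G(u)+V),
\]
where
\begin{align*}
 G(u)&=\E_v\sum_{j\in I}\rho(X[j-u],X[j-v]),\qquad V=\E_v\Phi(v),\\
 R(u)&=\E_v\sum_{j\in I}
   \bigl\langle\varphi_{X[j-v]}(X[j-u]),\,\chi_{X[j-v]}(y_j)\bigr\rangle .
\end{align*}
Both $v$ and $v-u$ lie in $B'$. Hence $G(u)\le D_1$ and
$V\le\tau(\Phi(0)+D_1)\le5\tau D_1$. The term $V$ does not depend on
$u$. Subtracting the same relation for the shift $0\in A'$ gives
\begin{equation}
 \Phi(u)=\Phi(0)+G(u)-G(0)+R(u)-R(0)+O(\delta'D_1).  \label{eq:cancel}
\end{equation}
It therefore suffices to estimate $G$ and $R$ on $A'$ within
$\delta'D_1$.

\paragraph{Estimating $G$.}
Substituting $z=j-v$ and $v'=v-u$ gives
\[
 G(u)=\sum_{z\in\Z_N}\sum_{v'\in B'}\frac{\rho(X[z+v'],X[z])}{|B|}\,
      \ind{v'+u\in B,\ z+v'+u\in I}.
\]
The weights in front of the indicator are known during preprocessing,
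do not depend on $u$, and sum to at most $2D_1$. Store their sum and
$O(\delta'^{-2}\log n)$ pairs $(z,v')$ sampled in proportion to them.
At query time, test the indicator on these pairs. Hoeffding's inequality
gives the required accuracy.

\paragraph{Estimating $R$.}
Let $\xi=(z,e)$ range over $z\in\Z_N$ and the coordinates $e$ of the
Euclidean space in~\eqref{eq:factor}. Put
\begin{align*}
 x_\xi(v)&=|B|^{-1/2}\,\ind{v\in B'}\,\varphi_{X[z]}(X[z+v])_e,\\
 w_\xi(v)&=|B|^{-1/2}\,\ind{v\in B,\ z+v\in I}\,\chi_{X[z]}(y_{z+v})_e .
\end{align*}
For $u\in A'$ we have $B-u\subseteq B'$, and so
$R(u)=\sum_{\xi,v}x_\xi(v-u)w_\xi(v)$. The norm bounds
in~\eqref{eq:factor} give
\[
 \|x\|^2\le2MD_1,\qquad \|w\|^2\le MV\le5\tau MD_1 .
\]
If $x=0$, then $R$ vanishes on $A'$. Otherwise take the median of
$O(\log n)$ means, each of $O(M^2/\delta'^2)$ samples from
Lemma~\ref{lem:fourier}. By Chebyshev's inequality and a union bound,
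this has the required accuracy for all $u\in A'$.

The family $x$ depends only on $X$, so the samples are drawn during
preprocessing. For each, store $z,e,\theta$, the symbol $X[z]$, and the
coefficient $\widehat x_\xi(\theta)/\pi_{\xi,\theta}$. One counter then
accumulates $\widehat w_\xi(\theta)$. When $y_j$ arrives, we test whether
$j-z\in B$ and, if so, add the term for $v=j-z$.
\end{proof}

We now remove the cyclic assumption and allow queries on subintervals.
For a prefix length $t$ and a shift $u\ge0$, define
\[
 \Delta_t(u)=\sum_{0\le j<t-u}\rho(P[j],P[j+u]).
\]
This is nondecreasing in $t$.

\begin{proposition}\label{prop:interval}
Fix $0\le a<b\le m$ and $D,\delta>0$ with $1/\delta=\Os(1)$. There is a
summary of $y=(y_j)_{a\le j<b}$ with the following property. Given a
shift $0\le u<b$ and an interval $J\subseteq[\max\{a,u\},b)$, it returns
$\bot$ or a number within $\delta D$ of
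\[
 \sum_{j\in J}\rho(P[j-u],y_j).
\]
It returns a number whenever
\begin{equation}
 \Delta_b(u)\le D\qquad\text{and}\qquad
 \sum_{a\le j<b}\rho(P[j],y_j)\le D.               \label{eq:promise}
\end{equation}
\end{proposition}
\begin{proof}
We may assume $\delta\le1$. Split the shifts $u<b$ with
$\Delta_b(u)\le D$ into groups. Take the least remaining shift $u_0$,
put $b'=b-u_0$, and group the shifts in the range $[u_0,u_0+b'/2]$. The
value $b'$ at least halves from one group to the next, so there are
$O(\log m)$ groups. We build a structure for each group, and answer
$\bot$ to shifts outside all the ranges.

Fix a group. For a member $u$, write $u'=u-u_0$. Comparing $P[j]$ and
$P[j+u']$ through $P[j+u]$ gives $\Delta_{b'}(u')\le2\tau D$. Put
$I=[\max\{a-u_0,0\},b')$ and $y'_j=y_{j+u_0}$. Under~\eqref{eq:promise},
comparing through $P[j+u_0]$ gives
$\sum_{j\in I}\rho(P[j],y'_j)\le2\tau D$.

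\paragraph{Closing the cycle.}
We extend $P[0:b']$ to a cyclic string $X$ with $\Delta(u')=O(D)$ for all
members of the group. Let $r\le b'/2$ be the largest $u'$. If $r=0$, take
$X=P[0:b']$. Otherwise let $N$ be the multiple of $r$ in $[2b',2b'+r)$.
For $0\le j<N$, put
\[
 f(j)=\min\{j,\,N-j,\,b'-1\}.
\]
Let $\iota(j)$ be a point of $[0,b')$ nearest to $f(j)$ among those
congruent to $j$ modulo $r$, and set $X[j]=P[\iota(j)]$. Then
$|\iota(j)-f(j)|<r$, and $\iota(j)=j$ for $j<b'$.

The function $f$ is $1$-Lipschitz on the cycle. Hence
$\iota(j+u')-\iota(j)$ is congruent to $u'$ modulo $r$ and is less than
$3r$ in absolute value. We can therefore walk from $\iota(j)$ to
$\iota(j+u')$ inside $[0,b')$ in $O(1)$ steps. Take a step $-r$ if
$\iota(j)+u'\ge b'$, then a step $+u'$, and then steps $\pm r$ toward
the target.

Every point on this walk is within $O(r)$ of $f(j)$ and is congruent to
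$j$ or $j+u'$ modulo $r$. The preimage under $f$ of an interval of length
$O(r)$ consists of at most two arcs of length $O(r)$. So each point is
visited for only $O(1)$ values of $j$. Summing~\eqref{eq:triangle} over
the walks gives
\[
 \Delta(u')=O\bigl(\Delta_{b'}(u')+\Delta_{b'}(r)\bigr)=O(D).
\]
Let $D_0=O(D)$ be an upper bound for these values and for $2\tau D$.

\paragraph{Interval queries.}
For a query $u=u_0+u'$ in the range of the group, put
$e_j=\rho(X[j-u'],y'_j)$ for $j\in I$. The desired sum is
$\sum_{j\in J-u_0}e_j$, since these indices satisfy $0\le j-u'<b'$.
We estimate it by the dyadic Count-Min method~\cite{CM05}. For each
dyadic length, hash the dyadic intervals of that length into $W$ buckets,
using $O(\log n)$ independent pairwise-independent functions. Apply
Proposition~\ref{prop:cyclic} with threshold $D_0$ and accuracy $1/W$ to
$I$, and to the part of $I$ in each bucket.

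Answer $\bot$ if any of these summaries does so at $u'$, or if the
estimate for $I$ exceeds $(2\tau+1)D_0$. Neither happens
under~\eqref{eq:promise}, since then $\sum_{j\in I}e_j\le2\tau D_0$.
Otherwise $\sum_{j\in I}e_j=O(D)$. For a fixed dyadic interval, the
other intervals in its bucket have total cost $O(D/W)$ with probability
at least $1/2$. The least estimate among its buckets is thus within
$O(D/W)$ of its own cost. With high probability this holds for all
dyadic intervals and shifts. Finally, $J-u_0$ is a disjoint union of
$O(\log m)$ dyadic intervals, so $W=O(\delta^{-1}\log m)$ suffices.
\end{proof}

\section{An anchored threshold matcher}
\label{sec:matcher}

Put $\mu=\ceil{\log_2m}+1$. We first show that short approximate periods
persist as the prefix grows, except at a few critical lengths.

\begin{lemma}\label{lem:critical}
Let $H_1>0$ and $H_2=2\mu^{\lambda+1}H_1$. One can compute in polynomial
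time a set $\mathcal C\subseteq[0,m]$ of $O(\log^2m)$ integers, including
$0$ and $m$, with the following property. If
$[t,t']\subseteq[0,m]$ avoids $\mathcal C$ and $0\le u\le t/(8\mu)$, then
\[
 \Delta_t(u)\le H_1\quad\Longrightarrow\quad\Delta_{t'}(u)\le H_2 .
\]
\end{lemma}
\begin{proof}
Suppose $u\ge0$ is a signed sum of at most $\mu$ shifts $u_l\ge0$, and
$\sum_lu_l\le t/2$. Then
\begin{equation}
 \Delta_t(u)\le2\mu^\lambda\sum_l\Delta_t(u_l).      \label{eq:walk}
\end{equation}
To see this, walk from $j$ to $j+u$, taking the positive steps first if
$j<t/2$ and the negative steps first otherwise. The walk stays in
$[0,t)$. Within each of the two cases, a given step uses different pairs
of positions for different $j$. Summing~\eqref{eq:triangle} proves the
claim.

Put $b_0=1$. Given $b_k<m$, let $b_{k+1}$ be the least $t>b_k$ such that
$t=m$, or $t$ is a power of two, or some \emph{witness}
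$u_k\le b_k/(4\mu)$ has
\[
 \Delta_{b_k}(u_k)\le H_1\qquad\text{and}\qquad\Delta_t(u_k)>H_2 .
\]
Let $\mathcal C$ consist of $0$ and all the $b_k$. If
$b_k<t\le t'<b_{k+1}$, then $t<2b_k$. A shift violating the lemma would
therefore have been a witness at $t'$, contrary to the choice of
$b_{k+1}$.

To bound $|\mathcal C|$, suppose that $\mu$ steps with witnesses start in
one range $[2^e,2^{e+1})$. Their witnesses sum to at most $2^{e-1}$.
Since $2^\mu>m+1$, two different subsets of these steps have the same sum
of witnesses. Let $k$ be the earliest step in their symmetric
difference. Then $u_k$ is a signed sum of witnesses $u_l$ with $l>k$.
Each of them satisfies
$\Delta_{b_{k+1}}(u_l)\le\Delta_{b_l}(u_l)\le H_1$. Now~\eqref{eq:walk}
gives $\Delta_{b_{k+1}}(u_k)\le H_2$, a contradiction. So each of the
$O(\log m)$ ranges contains $O(\mu)$ points of $\mathcal C$.
\end{proof}

We will twice use the following selection rule.

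\begin{lemma}\label{lem:scales}
Let $d$ be zero or lie in $[m^{-O(1)},m^{O(1)}]$. Suppose that for each
power of two $H$ we have a value $E_H$ with $|E_H-d|\le\eps H/8$ whenever
$d\le H$. Then $O(\log m)$ of these values determine a relative-$\eps$
estimate of $d$.
\end{lemma}
\begin{proof}
Scan $H$ downward, starting above the range and ending below it. Return
the first $E_H\ge H/4$, or zero if there is none. If $d\le H$ and
$E_H<H/4$, then $d\le H/2$, so every inspected value is accurate. If we
stop at $H$, then $d\ge H/8$. If we never stop, then $d=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Write $d_t(s)=\rho(P[0:t],T[s:s+t])$. By Lemma~\ref{lem:scales}, it
suffices to fix $H$ and estimate $d_m(s)$ within $\eps H/8$ whenever
$d_m(s)\le H$. For $0\le u\le t\le t'$, condition~\eqref{eq:triangle}
gives
\begin{align}
 \Delta_t(u)&\le\tau\bigl(d_t(\alpha)+d_t(\alpha+u)\bigr),
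                                                    \label{eq:period}\\
 d_{t'}(\alpha)&\le d_t(\alpha)
     +\tau\bigl(\Delta_{t'}(u)+d_{t'}(\alpha+u)\bigr). \label{eq:extend}
\end{align}
For the first, compare $P[j]$ and $P[j+u]$ through $T[\alpha+u+j]$. For
the second, compare $P[j]$ and $T[\alpha+j]$ through $P[j-u]$, for
$t\le j<t'$.

Put $H_1=4\tau H$, take $H_2$ and $\mathcal C$ from
Lemma~\ref{lem:critical}, and set
\[
 H_3=2H+\tau(H_2+2H),\qquad D=\tau(H_3+H)=\Os(H).
\]

\paragraph{Stages.}
Let $K=48\mu$ and $h(t)=\floor{\dist(t,\mathcal C)/K}$. Define $t_0=0$
and $t_{i+1}=t_i+\max\{1,h(t_i)\}$. This sequence skips no point of
$\mathcal C$ and takes $O(K\log m)$ steps between consecutive ones. It
therefore reaches $t_Q=m$ with $Q=O(\log^4m)$. Put $t_{-1}=0$, and
$t_i=m$ for $i>Q$. Stage $i$, for $0\le i<Q$, has tolerance
$h_i=h(t_{i+1})$. Thus $h_i\le t_{i+2}-t_{i+1}$ and $h_{Q-1}=0$.
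Distance to $\mathcal C$ is $1$-Lipschitz, so
\begin{equation}
 t_{i+1}-t_i\le\max\{1,\,2\dist(t,\mathcal C)/K\}
 \qquad\text{for }t\in\{t_i,t_{i+1}\}.               \label{eq:step}
\end{equation}

For stage $i$, prepare the summary of Proposition~\ref{prop:interval}
with $[a,b)=[t_i,t_{i+2})$, threshold $D$, and additive error
$\eps H/(8Q)$. The summary \emph{of $\alpha$} at stage $i$ is built from
$y_j=T[\alpha+j]$. This input is fixed for each pair $(i,\alpha)$. By a
union bound, we may assume that the summaries of all pairs are correct,
whether or not the algorithm builds them. The adaptive choices below
then need no further probabilistic argument.

\paragraph{Anchors and chains.}
Time $t$ is the moment when exactly $t$ symbols have been read. Each
stage declares some alignments to be \emph{anchors} and builds their
summaries. Anchors of stage $i$ will be more than $h_i$ apart. The
stage-$i$ anchor \emph{of $s$} is the one in $[s-h_i,s]$, if there is
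one. For $i>0$, every stage-$i$ anchor will itself have a stage-$(i-1)$
anchor. So an anchor $\alpha_i$ of stage $i$ determines a \emph{chain}
\[
 \alpha_0\le\alpha_1\le\cdots\le\alpha_i,\qquad
 \alpha_{j+1}-\alpha_j\le h_j .
\]
It keeps pointers to the summaries of its whole chain. The $j$th summary
covers the text interval $[\alpha_j+t_j,\alpha_j+t_{j+2})$. Since
$h_j\le t_{j+2}-t_{j+1}$, these intervals together cover
$[\alpha_0,\alpha_i+t_{i+2})$.

The procedure $\Eval(s,i)$ is run at time $s+t_{i+2}$. It returns $\bot$
if $s$ has no stage-$i$ anchor. Otherwise let $\alpha_i$ be that anchor.
All summaries in its chain are complete by now. Split
$[s,\alpha_i+t_{i+2})$ into at most $Q$ nonempty intervals, each covered
by one of them. Query the $j$th summary on its interval, translated by
$-\alpha_j$, with shift $s-\alpha_j$. Return the sum of the answers, or
$\bot$ if any answer is $\bot$. A numerical result is within $\eps H/8$
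of
\begin{equation}
 d_t(s),\qquad\text{where } t=\alpha_i+t_{i+2}-s\in[t_{i+1},t_{i+2}].
                                                    \label{eq:eval}
\end{equation}

At time $s+t_i$, alignment $s$ \emph{passes} stage $i$ if both of the
following hold.
\begin{enumerate}
\item Either $i=0$, or $s$ has a stage-$(i-1)$ anchor.
\item Either $i\le1$, or $\Eval(s,i-2)$ returns a number at most $3H/2$.
\end{enumerate}
If $s$ passes and $[s-h_i,s)$ contains no stage-$i$ anchor, then $s$
becomes one. Its summary starts with the next text symbol.
By~\eqref{eq:eval},
\begin{equation}
 d_{t_{i-1}}(\alpha)\le2H\qquad
 \text{for every stage-$i$ anchor }\alpha.           \label{eq:anchor}
\end{equation}
At time $s+m$ we output $\Eval(s,Q-1)$. By~\eqref{eq:eval}, a numerical
output is within $\eps H/8$ of $d_m(s)$.

\paragraph{Close alignments are never lost.}
Assume $d_m(s)\le H$. We claim that $\Eval(s,i)$ returns a number
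whenever $s$ has a stage-$i$ anchor. That number is at most $3H/2$.
Induction on $i$ then shows that $s$ passes every stage, has an anchor
at every stage, and receives a numerical output.

To prove the claim, consider the chain of the anchor. We show that
\begin{equation}
 d_{t_{j+2}}(\alpha_j)\le H_3\qquad(0\le j\le i).     \label{eq:sound}
\end{equation}
Let $s'=\alpha_{j+3}$ if $j+3\le i$, and let $s'=s$ otherwise. In both
cases $d_{t_{j+2}}(s')\le2H$, by~\eqref{eq:anchor} or by the assumption.
Put $u=s'-\alpha_j$. If $u=0$, we are done.

Otherwise let $x$ be the largest distance to $\mathcal C$ among
$t_{j+1},t_{j+2},t_{j+3}$, attained at $t^\ast$. Then
$1\le u\le3\floor{x/K}$, so $x\ge K$. By~\eqref{eq:step}, a step with an
endpoint within $x/2$ of $t^\ast$ has length at most $4x/K\le x/8$. Each
of $t_{j-1},\ldots,t_{j+3}$ is at most four steps from $t^\ast$, and is
therefore within $x/2$ of it. So $[t_{j-1},t_{j+2}]$ avoids
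$\mathcal C$. As $0\in\mathcal C$, we also have $t_{j-1}\ge x/2$, and
hence $u\le t_{j-1}/(8\mu)$.

Now~\eqref{eq:period} and~\eqref{eq:anchor} give
$\Delta_{t_{j-1}}(u)\le H_1$. Lemma~\ref{lem:critical} gives
$\Delta_{t_{j+2}}(u)\le H_2$, and~\eqref{eq:extend}
gives~\eqref{eq:sound}.

If $\Eval(s,i)$ queries the $j$th summary, then $s-\alpha_j<t_{j+2}$.
By~\eqref{eq:period} and~\eqref{eq:sound},
\[
 \Delta_{t_{j+2}}(s-\alpha_j)\le\tau(H_3+H)=D .
\]
Together with~\eqref{eq:sound}, this verifies~\eqref{eq:promise}. So the
query returns a number, which proves the claim.

\paragraph{Resources.}
A stage-$i$ anchor $\alpha$ is created at time $\alpha+t_i$. It is last
looked up at time $\alpha+h_i+t_{i+2}$ at the latest, and we retire it
then. We keep a summary only while some unretired anchor points to it.
By~\eqref{eq:step}, the lifetime of an anchor is $O(h_i+1)$. Anchors of
stage $i$ are at least $h_i+1$ apart, so each stage has $O(1)$ unretired
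anchors. Thus $O(Q^2)$ summaries are kept, in $\Os(S)$ space. Each symbol
is read by $O(Q)$ summaries and triggers $O(Q^2)$ queries, which gives
the time bound.
\end{proof}

\section{From additive costs to symmetric norms}
\label{sec:norms}

We recover a symmetric norm from the number of coordinates above each
level. Each such count is approximated by the difference of two tame
costs. Fix $q\ge2$, and take parameters $\kappa\in[1,m]$, $v\in[1,2U]$,
and $\gamma\in[\eps,1/2]$. Write $\bar x=\min\{|x|,1\}$. Let $\psi(x)$ be
$0$ for $|x|\le1/(1+\gamma)$, be $1$ for $|x|\ge1$, and be linear in
$|x|$ between. Put
\[
 g_0(x)=\bar x^{\,q}+\bar x^{\,2}/\kappa,\qquad g_1=g_0+\psi .
\]
Both functions are even and nondecreasing in $|x|$, and
$g_0\le g_1\le(1+2^q)g_0$. The term $\bar x^{\,q}$ will make the cost
tame, and the term $\bar x^{\,2}/\kappa$ will make its comparator small.

Let $g$ be $g_0$ or $g_1$. Since $g_0(\sigma)/\sigma$ is nondecreasing on
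$(0,1]$, differentiation gives
\begin{equation}
 |g'(x)|=O\bigl(g_0(\sigma)/(\gamma\sigma)\bigr)
 \qquad(0<\sigma\le1,\ \bar x\le3\sigma)            \label{eq:lipschitz}
\end{equation}
wherever the derivative exists.

\begin{lemma}\label{lem:tame}
The cost $\rho(a,b)=g((a-b)/v)$ is tame.
\end{lemma}
\begin{proof}
Since $g_0(kx)\le k^qg_0(x)$, condition~\eqref{eq:triangle} holds with
$\lambda=2q+1$. For~\eqref{eq:factor}, put $x=(a-c)/v$ and $y=(b-c)/v$.
We must factor the symmetric kernel
\[
 F(x,y)=g(x-y)-g(x)-g(y).
\]
It is $O(g_0(x)+g_0(y))$ in absolute value. It vanishes if $x=0$ or
$y=0$, so we set $\varphi_c(c)=\chi_c(c)=0$ and assume $x,y\ne0$.

Let $\eta$ be a small constant multiple of $\gamma\delta$. Round $y$
toward zero to a point $\tilde y$ of the grid
$\{\pm(1+\eta)^{-i},\,\pm(1+\eta i):i\ge0\}$. Only polynomially many grid
points can arise, and $|y-\tilde y|\le\eta\bar y$.
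By~\eqref{eq:lipschitz} with $\sigma=\max\{\bar x,\bar y\}$,
\[
 |F(x,y)-F(x,\tilde y)|=O(\eta/\gamma)\,(g_0(x)+g_0(y)).
\]
Next, if $\bar x<\eta\bar t$, then~\eqref{eq:lipschitz} with
$\sigma=\bar t$ gives
\[
 |F(x,t)|\le g(x)+|g(t-x)-g(t)|=O(\eta/\gamma)\,g_0(t).
\]
The symmetric bound holds if $\bar t<\eta\bar x$. Let $F_x(t)=F(x,t)$
when $\eta\le\bar x/\bar t\le1/\eta$, and let $F_x(t)=0$ otherwise. Then
$F_x(\tilde y)$ approximates $F(x,y)$ within the error allowed
by~\eqref{eq:factor}.

It remains to factor $F_x(\tilde y)$ exactly. If $|t|\ge1$ and
$|t-x|\ge1$, then $F_x(t)$ equals $e(x):=-g(x)\ind{\bar x\ge\eta}$. Put
$F^\circ_x(t)=F_x(t)-e(x)\ind{|t|\ge1}$. This is nonzero only if
$\eta\le\bar x/\bar t\le1/\eta$ and, in addition, $|t|<1$ or $|t-x|<1$.
There are $O(\eta^{-2})$ such grid points. At each of them,
$g_0(t)/g_0(x)\in[\eta^q,\eta^{-q}]$, and so
$F^\circ_x(t)^2/g_0(t)=O(\eta^{-q})g_0(x)$. With one coordinate for each
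grid point $t$ and one more coordinate, set
\begin{align*}
 \varphi_c(a)&=\Bigl(\bigl(F^\circ_x(t)/\sqrt{g_0(t)}\bigr)_t,\ e(x)\Bigr),\\
 \chi_c(b)&=\Bigl(\bigl(\sqrt{g_0(t)}\,\ind{t=\tilde y}\bigr)_t,\
                  \ind{|y|\ge1}\Bigr).
\end{align*}
Their inner product is $F_x(\tilde y)$. Their squared norms are
$O(\eta^{-q-2})g(x)$ and at most $2g(y)$.
\end{proof}

The comparator combines subsampling with CountSketch~\cite{CCF04}, in
the manner of~\cite{IW05}.

\begin{lemma}\label{lem:comparator}
For $\delta\le\eps$, the same cost has a fast comparator with space
$\kappa(\delta^{-1}\log m)^{O(1)}$.
\end{lemma}
\begin{proof}
Put $x_j=(X[j]-Y[j])/v$. By Lemma~\ref{lem:scales}, we may assume
$\sum_jg(x_j)\le H$ and aim for additive error $\delta H/8$. For
$\sigma=1,\frac12,\frac14,\ldots$, let
\[
 f_\sigma(x)=g(\min\{|x|,\sigma\})-g(\min\{|x|,\sigma/2\}).
\]
These functions are nonnegative and sum to $g$. As
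$g(\sigma)=O(\sigma^2)$, all but the first $O(\log m)$ of them contribute
at most $\delta H/16$ in total. It suffices to estimate each remaining
sum $\sum_jf_\sigma(x_j)$ within $O(\beta H)$, where $\beta$ is a small
constant multiple of $\delta/\log m$.

Fix $\sigma$ and put $h=g(\sigma)$, so that $f_\sigma\le h$. Sample the
positions pairwise independently at a rate $\pi$ equal to
$\min\{1,h/(\beta^2H)\}$, rounded up to a power of two. With probability
at least $9/10$, the following three statements hold.
\begin{enumerate}
\item The sum of $f_\sigma(x_j)/\pi$ over the sample is within
$O(\beta H)$ of its mean. Indeed, its variance is at most
$(\pi^{-1}-1)hH\le\beta^2H^2$.
\item The sample has $O(\pi H/h)$ positions with $|x_j|\ge\sigma/4$.
Indeed, each such position has $g(x_j)=\Omega(h)$.
\item The sum $Z$ of $\min\{x_j^2,\sigma^2\}$ over the sample is
$O(\kappa\sigma^2/\beta^2)$. Indeed, each term is
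$O(\kappa\sigma^2g(x_j)/h)$. For $|x_j|\ge\sigma$ this follows from
$g(x_j)\ge h$. Otherwise it follows from $x_j^2\le\kappa g(x_j)$ and
$h=O(\sigma^2)$.
\end{enumerate}
Hash the sampled positions into $W$ buckets, with pairwise-independent
hashes and signs, and maintain the signed sum of the $x_j$ in each
bucket. The contribution of $X$ is computed during preprocessing. A
position collides with another one of magnitude above $\sigma$ with
probability at most $Z/(\sigma^2W)$. The remaining positions add noise of
variance at most $Z/W$. Take $W=O(\kappa\gamma^{-2}\beta^{-4})$ and the
median over $O(\log n)$ tables. With high probability, this estimates
every sampled $x_j$ within $\gamma\beta\sigma$.

Scan the sample, and output the sum of $f_\sigma/\pi$ over these
estimates. A position with $|x_j|<\sigma/4$ contributes zero, as it
should. By~\eqref{eq:lipschitz}, any other position contributes error
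$O(\beta h/\pi)$. The total error is $O(\beta H)$. A median of
$O(\log n)$ repetitions gives high probability. For strings of length
$L$, the time is $(L+\kappa)(\delta^{-1}\log m)^{O(1)}$. When
$L\le\kappa$, we store $X$ and compare directly instead.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symmetric}]
Let $\gamma$ be the power of two in $(\eps/4,\eps/2]$. Use the levels
$v_i=(1+\gamma)^i$ for $0\le i\le L$, where $L$ is least with $v_L\ge U$.
At each level, run the matchers of Theorem~\ref{thm:transfer} for $g_0$
and $g_1$ at an accuracy $\eps'\le\gamma$ chosen below.
Lemmas~\ref{lem:tame} and~\ref{lem:comparator} apply with $\eps'$ in
place of $\eps$.

Fix an alignment, and put $z=P-T[s:s+m]$ and $r=\ell(z)$. If $z=0$, all
estimates below are zero, so assume $r>0$. Let $z^*_1\ge\cdots\ge z^*_m$
be the sorted magnitudes. Let $n_i=|\{j:z^*_j\ge v_i\}|$ and
$n_{-1}=n_0$. The two costs at level $i$ differ by
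\[
 N_i=\sum_j\psi(z^*_j/v_i)\in[n_i,n_{i-1}].
\]

\paragraph{Accuracy of the counts.}
Put $\beta=\eps/(2L+2)$. Let $k_i$ be the largest $k\in[0,m]$ with
$v_i\nu(k)\le\beta r$. We claim that
\begin{equation}
 \sum_jg_0(z^*_j/v_i)=O(\beta^{-q}\kappa_q\log m)\,(k_i+1).
                                                     \label{eq:level}
\end{equation}
This is clear if $k_i=m$. Otherwise put $a=k_i+1$. Symmetric norms are
monotone in the magnitudes of the coordinates, so $z^*_j\nu(j)\le r$.
Hence $z^*_j/v_i\le\nu(a)/(\beta\nu(j))$. For $j\ge a$, the definitions
of $\kappa_q$ and $\kappa$ now give
\[
 g_0(z^*_j/v_i)\le(\beta^{-q}\kappa_q+\beta^{-2})\,a/j .
\]
Each term with $j<a$ is at most $2$. Summing proves~\eqref{eq:level}.

Take $\eps'$ to be a sufficiently small constant multiple of
$\beta^q/(\kappa_q\log m)$. By~\eqref{eq:level}, the difference of the
two estimates at level $i$ is less than $(k_i+1)/2$ away from $N_i$.
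Round it to the nearest integer $\tilde n_i\in[0,m]$. Then
\begin{equation}
 n_i-k_i\le\tilde n_i\le n_{i-1}+k_i .               \label{eq:counts}
\end{equation}

\paragraph{Reconstruction.}
Put $w_0=1$ and $w_i=v_i-v_{i-1}$ for $i\ge1$. Output $\ell(\tilde z)$,
where $\tilde z=\sum_iw_i1^{\tilde n_i}$. Coordinatewise,
\[
 \sum_iw_i1^{n_i}\ge z^*/(1+\gamma),\qquad
 \sum_iw_i1^{n_{i-1}}\le(1+\gamma)z^* .
\]
Monotonicity, the triangle inequality, and~\eqref{eq:counts} give
\[
 |\ell(\tilde z)-r|\le\gamma r+\sum_iw_i\nu(k_i)
   \le\gamma r+(L+1)\beta r\le\eps r .
\]
There are $\Os(1)$ matchers and $1/\eps'=\Os(\kappa_q)$, which gives the
stated space and time.

\paragraph{Lower bound.}
Suppose two parties hold $x,y\in\{0,\ldots,t\}^N$, with $t\ge2$.
Bar-Yossef et al.~\cite{BJKS04} proved that distinguishing
$\|x-y\|_\infty\le1$ from $\|x-y\|_\infty\ge t$, with small constant
error, takes $\Omega(N/t^2)$ bits of randomized communication. Let
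$a\le b$ attain $\kappa$. Put $N=\floor{b/a}$ and
$t=\ceil{4\nu(b)/\nu(a)}$. Since $\kappa\ge1$, we have $t\le5\sqrt m$.
Form $P$ from $x$ and $T$ from $y$ by repeating each entry $a$ times and
padding with zeros. In the first case $\ell(P-T)\le\nu(b)$. In the second,
$\ell(P-T)\ge t\nu(a)\ge4\nu(b)$. So the preprocessed pattern is a
message that solves the problem, and its length is
$\Omega(N/t^2)=\Omega(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
For $L_p$ we have $\nu(k)=k^{1/p}$. Hence $\kappa=\max\{1,m^{1-2/p}\}$,
and $\kappa_q=1$ for $q=\max\{2,p\}$. Apply Theorem~\ref{thm:symmetric}.
For Hamming distance, apply Theorem~\ref{thm:transfer} to $g_0$ with
$q=2$ and $v=\kappa=1$, which gives the cost $2\cdot\ind{a\ne b}$.
\end{proof}

\section*{AI disclosure}

An AI model derived the results and wrote this paper.

\appendix
\section{Finite-precision implementation}
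\label{sec:precision}

Before preprocessing, round each value of $\rho$ to a dyadic rational,
with an inverse-polynomial relative error far below every accuracy in
use. This preserves~\eqref{eq:triangle} with $\lambda+1$ in place of
$\lambda$. It changes the errors in~\eqref{eq:factor} and in the
comparator by at most a constant factor. All comparisons that define the
sets $A$, the groups, and $\mathcal C$ are then exact.

In Lemma~\ref{lem:fourier}, mix the energy distribution equally with the
uniform one, and round the result to dyadic probabilities. The factor
$4$ in the lemma leaves room for this. Every probability is now at least
$m^{-O(1)}$, so all stored coefficients are polynomially bounded. Each
counter receives at most $3m$ additions. Keeping $O(\log m)$ bits of each
coefficient, phase, and coordinate of $\chi_c$ therefore gives any
prescribed inverse-polynomial error. The other sampling distributions
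are needed only up to inverse-polynomial total variation distance.

In Section~\ref{sec:norms}, take $\eta$ to be a power of two. The levels
and grid points are then rationals with $(\delta^{-1}\log m)^{O(1)}$
bits, so $\tilde y$ is found exactly. The CountSketch counters, scaled by
$v$, are polynomially bounded integers.

\section{Large approximation factors}
\label{sec:coarse}

\begin{proof}[Proof of Corollary~\ref{cor:coarse}]
We replace $\ell$ by a nearby norm with $\kappa_q=1$. Put
\[
 q=\max\{2,2/\eta\},\qquad D_0=\frac D{3(1+\log_2m)},\qquad
 \kappa'=\max\{1,\kappa/D_0^2\}.
\]
We may assume that $m$ is large, so that $D_0\ge m^{1/q}$. With
$f(t)=\max\{t^{1/q},\sqrt{t/\kappa'}\}$, define
\[
 \nu'(b)=\max_{1\le a\le b}\nu(a)f(b/a),\qquad
 \ell'(z)=\max_{1\le b\le m}\frac{\nu'(b)}b\sum_{j\le b}z^*_j .
\]
Then $\nu\le\nu'\le D_0\nu$. The function $\nu'$ is nondecreasing. Also
$\nu'(b)/b$ is nonincreasing, because $\nu(b)/b$ and $f(t)/t$ are. So
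$\ell'$ is a symmetric norm with $\ell'(1^k)=\nu'(k)$. For $t,t'\ge1$ we
have $f(tt')\ge f(t)f(t')$, and hence $\nu'(b)\ge\nu'(a)f(b/a)$. Thus
$\ell'$ has $\kappa_q=1$ and $\kappa_2\le\kappa'$.

Averaging over permutations of the $b$ largest coordinates gives
$\ell'\le D_0\ell$. Splitting $z^*$ into dyadic blocks gives
$\ell\le(1+\log_2m)\ell'$. Theorem~\ref{thm:symmetric} for $\ell'$, with
$\eps=1/2$, therefore gives a factor-$D$ estimate of $\ell$ after
rescaling. For the lower bound, assume $D^2\le\kappa$ and repeat the
argument of Section~\ref{sec:norms} with
$t=\ceil{2D\nu(b)/\nu(a)}\le3\sqrt m$.
\end{proof}

\section{Reduction from private information retrieval}
\label{sec:separation}

We use the two-server protocol of Dvir and Gopi~\cite{DG16} in the
following form. For every large $k$, there are
$h=\exp(O(\sqrt{\log k\log\log k}))$, distinct vectors
$u_1,\ldots,u_k\in\Z_6^h$, and a table $A_x:\Z_6^h\to\{0,1\}^{O(h)}$ for
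each database $x\in\{0,1\}^k$. For all $x$, $i$ and $z$, a fixed decoder
recovers $x_i$ from $i$, $z$, $A_x(z)$ and $A_x(z+u_i)$.

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Put $R=600h$ and $m=R^h$. For $0\le j<m$, let $z(j)$ be the vector of
base-$R$ digits of $j$, reduced modulo $6$. Call $j$ \emph{regular} if
all its digits are below $R-6$. At least $0.99m$ positions are regular.
Let $s_i$ be the integer whose digits are the entries of $u_i$, taken in
$\{0,\ldots,5\}$. Adding $s_i$ to a regular $j$ causes no carry, so
$z(j+s_i)=z(j)+u_i$ and $j+s_i<m-1$.

The alphabet consists of a blank and the triples $(b,j,a)$, where
$b\in\{0,1\}$, $0\le j<m$, and $a$ is a possible table entry. Its size is
$m^{O(1)}$. Put $(0,j,a)$ and $(1,j+s_i,a')$ at distance $2$ if $j$ is
regular and the decoder outputs $1$ on $(i,z(j),a,a')$. Put all other
pairs of distinct symbols at distance $1$. Any such assignment is a
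metric, and this one does not depend on $x$.

Let $P[j]=(0,j,A_x(z(j)))$. Let $T[j]=(1,j,A_x(z(j)))$ for $j<m-1$, and
continue $T$ with blanks to length $2m$. The distance at alignment $s_i$
is $m$ if $x_i=0$, and at least $1.99m$ if $x_i=1$. From the state of a
relative-$1/4$ matcher after $m-1$ symbols, we can therefore recover $x$
with high probability by feeding it blanks. So this state has $\Omega(k)$
bits. Since $\log\log m=O(\sqrt{\log k\log\log k})$, we have
$\log k=\Omega((\log\log m)^2/\log\log\log m)$.

For one comparison, first estimate the Hamming distance by
Lemma~\ref{lem:comparator}. Then multiply by the mean cost of
$O(\delta^{-2}\log n)$ uniformly sampled mismatches. To sample a mismatch,
number the symbols from $0$ to $U-1$ and encode $a$ as $a+4Ua^2$. The
difference of two distinct codes determines $a-b$ and $a^2-b^2$, and
hence both symbols. The $L_0$ sampler of~\cite{JST11} is a linear sketch
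of polylogarithmic size that returns a uniform nonzero coordinate and its
value, up to inverse-polynomial failure probability. Apply it to the
difference of the encoded strings.
\end{proof}

\end{document}
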